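\documentclass[12pt,reqno]{amsart}
\usepackage{fullpage}
\usepackage{amssymb,amsthm,amsmath,mathtools,mathrsfs}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\un}{\mathbf{1}}
\newcommand{\hh}{\mathbf{h}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\pslab}{p_{\mathrm{slab}}}

\title[Sharpness for monotone reversible IPS]{Sharpness for monotone reversible Interacting Particle Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that exponential ergodicity is generic among monotone reversible finite-range Interacting Particle Systems (IPS) on $\{0,1\}^{\Z^d}$, in every dimension. If an external field $h$ is added to any such system, the resulting IPS is exponentially ergodic for all $h$ outside a closed set of Lebesgue measure zero. This answers a question of B\'erard, Dembin and Mar\^ech\'e \cite{BDM} for reversible dynamics. The main step is a sharpness theorem that needs no symmetry and no correlation inequality beyond monotonicity: mixing is exponential exactly when the derivative of the magnetization is finite and equal to the susceptibility. The proof also covers the random-cluster model with any $q\ge1$ in dimension $d\ge3$. For an open set of full measure of parameters above the slab threshold, it gives exponential mixing, and exponential decay of truncated correlations in the ordered states of the Potts model.
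\end{abstract}

\maketitle

\textbf{MSC classification:} Primary 60K35; Secondary 82B20, 82C22.

\textbf{Keywords:} interacting particle systems, sharpness, weak mixing, random-cluster model, OSSS inequality.

\section{Introduction}

\subsection{Sharpness for IPS}

In percolation theory, \emph{sharpness} says that slow decay of connection probabilities does not persist below the critical point: an arbitrarily small decrease of the parameter makes the decay exponential \cite{AB,Men}. The contact process behaves in the same way \cite{BG}. B\'erard, Dembin and Mar\^ech\'e \cite{BDM} extended this to all monotone finite-range \emph{interacting particle systems (IPS)} for which the empty configuration is absorbing. They showed that if such a system is \emph{ergodic}, meaning that it loses the memory of its initial state, then raising its death rates by any amount makes the loss of memory exponentially fast. They asked whether the absorbing state can be dispensed with: is every monotone ergodic system a limit of exponentially ergodic ones?

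We prove that the answer is positive for \emph{reversible} systems, in all dimensions. By a theorem of Martinelli and Olivieri \cite{MO}, the question is then one of equilibrium statistical mechanics. Consider a monotone lattice model in an external field $h$. Convexity of the pressure shows that phases coexist for at most countably many values of $h$. It says nothing about \emph{critical} values, at which the Gibbs measure is unique but the influence of the boundary decays slowly. Could these fill an interval? For the Ising model they cannot, but the proofs use tools that are special to it and to its close relatives. For a general model, there is not even a known parameter in which the influence of the boundary is monotone.

We show that the critical values always have measure zero. The argument uses only monotonicity, translation invariance and a spatial Markov property. It is flexible enough to reach the supercritical random-cluster model, whose interaction has infinite range.

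\subsection{Model and results}

Throughout, $|x|$ is the supremum norm and $\Lambda_n\coloneqq\{x\in\Z^d:|x|\le n\}$. Fix $R\ge1$ and two rates $c_0,c_1:\{0,1\}^{\Lambda_R}\to(0,\infty)$, regarded as functions on $\{0,1\}^{\Z^d}$. Write $\xi^{x,i}$ for the configuration $\xi$ with its value at $x$ set to $i$. For $h\in\R$, consider the generator
\begin{equation}\label{e:gen}
L_hf(\xi)\coloneqq\sum_{x\in\Z^d}\Big(c_1(\xi(x+\cdot))\big(f(\xi^{x,1})-f(\xi)\big)+e^{-h}c_0(\xi(x+\cdot))\big(f(\xi^{x,0})-f(\xi)\big)\Big).
\end{equation}
We call $\mathscr L_{\rm rev}$ the set of generators $L_0$ with the following two properties.
\begin{itemize}
\item[(i)] Monotonicity: $c_1$ is non-decreasing and $c_0$ is non-increasing.
\item[(ii)] Reversibility: there is a translation-invariant interaction $(\Phi_A)$ of range $R$ with
\[
\frac{c_1(\xi^{0,0})}{c_0(\xi^{0,1})}=\exp\sum_{A\ni0}\big(\Phi_A(\xi^{0,1})-\Phi_A(\xi^{0,0})\big)\quad\text{for all }\xi.
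\]
\end{itemize}
Here $\Phi_A$ is a real function of the coordinates in $A$, which vanishes when $A$ has diameter larger than $R$. If $L_0\in\mathscr L_{\rm rev}$, then $L_h\in\mathscr L_{\rm rev}$ for all $h$. A monotone IPS $(X_t)_{t\ge0}$ is \emph{exponentially ergodic} if, for some $C,c>0$ and all $t\ge0$,
\[
\P(X_t(0)=1\mid X_0=\mathbf 1)-\P(X_t(0)=1\mid X_0=\mathbf 0)\le Ce^{-ct}.
\]

\begin{thm}\label{t:IPS}
Let $d\ge1$ and $L_0\in\mathscr L_{\rm rev}$. The set of $h\in\R$ for which the IPS with generator $L_h$ is not exponentially ergodic is closed and has Lebesgue measure zero.
\end{thm}

Ergodicity of $L_0$ is not assumed. The exceptional set can be non-empty, as the critical Ising model shows. We give $\mathscr L_{\rm rev}$ the topology of convergence of the rates.

\begin{cor}\label{c:dense}
The exponentially ergodic generators form an open and dense subset of $\mathscr L_{\rm rev}$.
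\end{cor}

We now state the underlying equilibrium result. Let $k\ge1$, and let $\Sigma\subset\{0,1\}^k$ contain the two constant vectors and be stable under $\vee$ and $\wedge$. For $\sigma\in\Sigma^{\Z^d}$, the $k$ coordinates of $\sigma(x)$ are the \emph{bits} of the site $x$, and $S_x$ is their sum. Given a finite set $\Lambda\subset\Z^d$, a boundary condition $\zeta\in\Sigma^{\Z^d}$ and a field $\hh=(h_x)_{x\in\Lambda}$, we consider the probability measure
\[
\mu^\zeta_{\Lambda,\hh}(\sigma)\ \propto\ \exp\Big(H_\Lambda(\sigma\zeta)+\sum_{x\in\Lambda}h_xS_x\Big),\qquad\sigma\in\Sigma^\Lambda,
\]
where $\sigma\zeta$ equals $\sigma$ in $\Lambda$ and $\zeta$ elsewhere. For two probability measures on a finite cube $\{0,1\}^E$, possibly without full support, we write $\nu\preccurlyeq\nu'$ for Holley's condition
\begin{equation}\label{e:holley}
\nu'(\sigma\vee\sigma')\,\nu(\sigma\wedge\sigma')\ge\nu'(\sigma')\,\nu(\sigma)\quad\text{for all }\sigma,\sigma'.
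\end{equation}
We treat two kinds of energy $H_\Lambda$. Each comes with an open interval $I$ of fields.

\smallskip
\noindent\textbf{(A) Monotone spin systems.} Here $d\ge1$, $I\coloneqq\R$, and $H_\Lambda=\sum_{A\cap\Lambda\ne\emptyset}\Phi_A$ for a translation-invariant interaction of range $R$. We require $\mu^\zeta_{\Lambda,0}\preccurlyeq\mu^{\zeta'}_{\Lambda,0}$ whenever $\zeta\le\zeta'$. The interaction of a generator in $\mathscr L_{\rm rev}$ is of this kind, with $k=1$: the ratio in (ii) is non-decreasing, and \eqref{e:holley} follows by changing one spin at a time. Larger values of $k$ allow for periodic interactions and for ordered spins such as those of the Blume--Capel model.

\smallskip
\noindent\textbf{(B) The random-cluster model.} Here $d\ge3$, $q\in[1,\infty)$ and $\Sigma=\{0,1\}^d$. The bits of $x$ tell which of the edges $\{x,x+e_i\}$, $1\le i\le d$, are open. The energy $H_\Lambda$ is $\log q$ times the number of open clusters containing an endpoint of an edge that belongs to a site of $\Lambda$. A constant field $h$ corresponds to the edge parameter $p=e^h/(1+e^h)$, and the boundary conditions $\mathbf 1$ and $\mathbf 0$ on a box are the wired and free ones. We let $I\coloneqq\{h:p>\pslab\}$. The \emph{slab threshold} $\pslab=\pslab(q,d)$ is the infimum of those $p$ for which, for some $\ell$, the probability that $0$ is connected to $x$ under the free measure on $[0,\ell]\times[-n,n]^{d-1}$ is bounded away from $0$, uniformly in $n$ and in the point $x$ of that set. It is conjectured to equal the critical point; see \cite[Section 5.7]{Gri}.

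\smallskip
In both cases $\mu^\zeta_{\Lambda,\hh}\preccurlyeq\mu^{\zeta'}_{\Lambda,\hh'}$ when $\zeta\le\zeta'$ and $\hh\le\hh'$. Let $\mu^+_{n,h}$ and $\mu^-_{n,h}$ be the measures on $\Lambda_n$ with constant field $h$ and boundary conditions $\mathbf 1$ and $\mathbf 0$, and let $\mu_h^\pm$ be their monotone limits as $n\to\infty$. The boundary influence, the magnetization and the susceptibility are
\[
\theta_n(h)\coloneqq\mu^+_{n,h}(S_0)-\mu^-_{n,h}(S_0),\qquad m(h)\coloneqq\mu_h^+(S_0),\qquad\chi(h)\coloneqq\sum_{y\in\Z^d}\Cov_{\mu_h^+}(S_0,S_y).
\]
We say that the model is \emph{exponentially mixing at $h$} if $\theta_n(h)\le Ce^{-cn}$ for some $C,c>0$ and all $n$. This property is also known as weak mixing.

\begin{thm}\label{t:main}
Consider a model of type {\rm(A)} or {\rm(B)}, and let $\mathcal D$ be the set of points of $I$ at which $m$ has a finite derivative.
\begin{itemize}
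\item[(a)] The model is exponentially mixing at $h\in I$ if and only if $h\in\mathcal D$ and $m'(h)=\chi(h)$.
\item[(b)] It is exponentially mixing at all but countably many points of $\mathcal D$.
\item[(c)] The points of $I$ at which it is exponentially mixing form an open set, whose complement in $I$ has Lebesgue measure zero.
\end{itemize}
\end{thm}

For integer $q\ge2$, an \emph{ordered state} of the Potts model is obtained from the wired random-cluster measure by giving colour $1$ to the infinite clusters and independent uniform colours in $\{1,\dots,q\}$ to the finite ones. Let $s(x)$ denote the colour of $x$.

\begin{cor}\label{c:potts}
Let $d\ge3$ and $q\in\{2,3,\dots\}$. For every $p$ in an open subset of full measure of $(\pslab,1)$, there are $C,c>0$ such that, in the ordered state,
\[
\big|\Cov(\un_{\{s(0)=i\}},\un_{\{s(x)=j\}})\big|\le Ce^{-c|x|}\quad\text{for all $x\in\Z^d$ and all colours $i,j$}.
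\]
\end{cor}

\subsection{Sketch of proof}

We couple two copies of the model with ordered fields and boundary conditions, and reveal spins only next to the sources of disagreement. If this exploration stops before it comes within distance $r$ of the origin, the two copies have the same conditional law at the origin. The difference $\Theta$ of their magnetizations is then controlled by how much the exploration has moved the two conditional expectations of $S_0$. The OSSS inequality bounds this quantity, and gives roughly
\[
\Theta\lesssim\sum_{|y|>r}\P(y\text{ is revealed})\,\Cov(S_0,S_y).
\]
The important feature is that the covariances are not conditioned on the exploration.

We use this inequality twice. The first time, the two copies are in infinite volume with nearby fields. This shows that $m'=\chi$ almost everywhere, which means that the response of $S_0$ to a small field comes almost entirely from a bounded neighbourhood of the origin.

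The second time, we suppose that the boundary influence decays slowly, and call $u$ its value in a well-chosen large box. We add a field $tw$ to the upper copy and $-tw$ to the lower one, outside $\Lambda_r$. The profile $w$ is of order $u$ in the bulk and increases towards the boundary, in such a way that $y$ is revealed with probability $O(tw(y))$. The right-hand side above is then at most a multiple of $t\Theta'(t)$, so $\Theta(t)\ge t^cu$. On the other hand, a field applied far from the origin has little effect, so $\Theta(t)\le(C+\varepsilon_rt)u$ with $\varepsilon_r\to0$. These bounds conflict when $t$ and then $r$ are large. The influence therefore decays faster than $n^{-d}$, and a finite-size criterion makes the decay exponential.

\subsection{Related works}

The OSSS inequality \cite{OSSS} was extended to monotone measures by Duminil-Copin, Raoufi and Tassion \cite{DRT}, who deduced subcritical sharpness for the random-cluster model. Theorem \ref{t:OSSS} below is a form of the two-function version given by Hutchcroft \cite{Hut}, and its proof is that of \cite{DRT}. In those papers and in \cite{BDM}, the quantity that decays is the probability of an increasing event. Here it is a difference of two such probabilities. The recent sharpness theorem of Campailla and Swart \cite{CS} concerns additive systems, which again have an absorbing state.

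For the Ising model, exponential mixing holds when $\beta<\beta_c$ or $h\neq0$; see \cite{ABF,Ott}. For general models of type (A), it is classical in perturbative regimes. For the supercritical random-cluster model in dimension $d\ge3$, the closest result is that of Duminil-Copin, Goswami and Raoufi \cite{DGR}, who treat $q=2$ at every $p>p_c$ by means of random currents. Extending their theorem to other spin systems is described as a major open problem in \cite{GKPPS}. To our knowledge, when $q\notin\{1,2\}$, exponential mixing in this phase was known only in perturbative regimes, such as $p$ close to $1$ or $q$ large.

Several of our tools are borrowed. The coupling is the disagreement percolation of van den Berg and Maes \cite{BM}, with the difference of fields represented by a ghost field as in \cite{AB}. In case (B) we use the coarse graining of Pisztora \cite{Pis}; good blocks also serve to screen boundary conditions in \cite{DGR}. That fast polynomial decay improves to exponential decay is well known for monotone systems \cite{MO}. Aizenman and Peled \cite{AP} used a comparable selection of scales, together with a field supported in a part of the box, for the planar random-field Ising model.

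\subsection{Open questions}

We do not know whether the exceptional set in Theorem \ref{t:main}(c) is always countable, nor whether exceptions really occur in (b). In case (B) one expects no exceptional value above the critical point; our method cannot exclude a null set of them. The slab threshold enters only through \eqref{e:pisztora}, so a proof of that estimate for all $p>p_c$ would extend our results to $(p_c,1)$. Finally, the argument is carried out on Gibbs measures, and we make no claim about non-reversible dynamics.

\subsection{Organization of the paper}

Section \ref{s:coupling} describes the sequential coupling and the screening property, and collects basic facts about the magnetization. Section \ref{s:OSSS} contains the OSSS inequality, the exploration process and the proofs of the results above.

\section{Coupling structure and local response}\label{s:coupling}

\subsection{Sequential construction}

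A probability measure $\nu$ on $\{0,1\}^E$, with $E$ finite, is called \emph{monotone} if $\nu\preccurlyeq\nu$. Let $\mathbf b=(b_1,\dots,b_J)$ be an enumeration of $E$ and let $\mathbf u\in(0,1)^J$. We define $\sigma=\Psi_\nu(\mathbf b,\mathbf u)$ recursively by
\[
\sigma_{b_j}=1\quad\Longleftrightarrow\quad u_j<\nu(\sigma_{b_j}=1\mid\sigma_{b_1},\dots,\sigma_{b_{j-1}}).
\]
Every conditioning met in this procedure has positive probability.

\begin{lem}\label{l:seq}
\begin{itemize}
\item[(a)] If $\nu\preccurlyeq\nu'$ and $\mathbf u\ge\mathbf u'$, then $\Psi_\nu(\mathbf b,\mathbf u)\le\Psi_{\nu'}(\mathbf b,\mathbf u')$.
\item[(b)] Let $\mathbf b$ and $\mathbf u$ be random, and let $(\mathcal G_j)_{0\le j\le J}$ be a filtration. Assume that $b_j$ is $\mathcal G_{j-1}$-measurable, and that $u_j$ is $\mathcal G_j$-measurable, uniform and independent of $\mathcal G_{j-1}$. For every stopping time $0\le\tau\le J$, the law of $\Psi_\nu(\mathbf b,\mathbf u)$ given $\mathcal G_\tau$ is $\nu$ conditioned on the values found at $b_1,\dots,b_\tau$.
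\end{itemize}
\end{lem}

\begin{proof}
By the four functions theorem \cite{AD}, condition \eqref{e:holley} passes to marginals. Apply it on $\{b_1,\dots,b_j\}$ to $(\omega,1)$ and $(\omega',0)$, where $\omega\le\omega'$ are configurations on the first $j-1$ bits. This gives $\nu(\sigma_{b_j}=1\mid\omega)\le\nu'(\sigma_{b_j}=1\mid\omega')$, and (a) follows by induction. For (b), note that for any function $f$ the process $\nu(f\mid\sigma_{b_1},\dots,\sigma_{b_j})$ is a $(\mathcal G_j)$-martingale with final value $f(\sigma)$.
\end{proof}

In particular, $\mu^\zeta_{\Lambda,\hh}$ is stochastically non-decreasing in $\zeta$ and $\hh$. By the Harris inequality for the $u_j$, increasing functions are positively correlated under it. Moreover, its conditional law in $W\subset\Lambda$, given the configuration $\sigma$ outside $W$, is $\mu^{\sigma\zeta}_{W,\hh}$. We refer to these three facts together as \emph{comparison}.

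\subsection{Screening of disagreements}\label{s:screen}

Fix $h\in I$ and put $\epsilon\coloneqq e^{-7}15^{-d}$. For an integer $K\ge1$ and $v\in\Z^d$, let
\[
Q_v\coloneqq Kv+\{0,\dots,K-1\}^d,\qquad \widehat Q_v\coloneqq Kv+\Lambda_{3K}.
\]
We call $v$ a \emph{block}. Two blocks are \emph{adjacent} if $|v-v'|=1$. For a set $\mathcal A$ of blocks, $\partial\mathcal A$ is the set of blocks outside $\mathcal A$ that are adjacent to it. We now choose $K$, a number $\delta_0>0$, and a notion of \emph{good} block that depends only on the bits in $\widehat Q_v$, so that
\begin{equation}\label{e:good}
\mu^\zeta_{\widehat Q_v,\hh}(v\text{ is not good})\le\epsilon\quad\text{for all $\zeta$, whenever $|h_z-h|\le\delta_0$ on $\widehat Q_v$}.
\end{equation}

In case (A), take $K=R$ and $\delta_0=1$, and declare all blocks good.

In case (B), call a translate of $\Lambda_n$ \emph{regular} if the open edges with both endpoints in it form one cluster touching all its faces, and no other cluster of diameter at least $n/10$. Pisztora \cite[Theorem 3.1]{Pis} proved that for $d\ge3$, $q\ge1$ and $p>\pslab$, there is $c>0$ such that, for all large $n$,
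\begin{equation}\label{e:pisztora}
\sup_\zeta\mu^\zeta_{\Lambda_n,h}(\Lambda_n\text{ is not regular})\le e^{-cn}.
\end{equation}
Declare $v$ good if both $\widehat Q_v$ and $Kv+\Lambda_K$ are regular. Choose $K$ so that this fails with probability at most $\epsilon/2$ at the constant field $h$. Changing the field by at most $\delta_0$ multiplies probabilities by at most $\exp(2d\delta_0|\widehat Q_v|)$, so \eqref{e:good} holds for small $\delta_0$. For a good block $v$, we call the large cluster of $\widehat Q_v$ its \emph{main cluster}. The main clusters of adjacent good blocks $v,v'$ intersect, since both contain the large cluster of $Kv+\Lambda_K$.

\begin{lem}\label{l:screen}
Let $\mathcal A$ be a set of blocks with finite complement, and let $W\subset\Z^d$ be disjoint from $\widehat Q_v$ for all $v\in\mathcal A\cup\partial\mathcal A$. Suppose that $\zeta$ and $\zeta'$ agree on $\widehat Q_v$ for every $v\notin\mathcal A$, and that all blocks of $\partial\mathcal A$ are good for them. Then $\mu^\zeta_{W,\hh}=\mu^{\zeta'}_{W,\hh}$ for every field $\hh$.
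\end{lem}

\begin{proof}
In case (A), $\zeta$ and $\zeta'$ agree within distance $R$ of $W$, and there is nothing more to prove.

In case (B), both measures have full support, so it suffices to compare their conditional probabilities for a single edge. Let $e$ be an edge belonging to a site $x_0\in W$. Let $\sigma,\sigma'$ be equal on $W$, and equal to $\zeta,\zeta'$ elsewhere. By symmetry, we only need to show the following: if a $\sigma$-open path $\gamma$ avoiding $e$ joins the endpoints of $e$, then so does a $\sigma'$-open path.

The block $v_0$ with $x_0\in Q_{v_0}$ is not in $\mathcal A\cup\partial\mathcal A$. Let $\mathcal U$ be its connected component in the complement of $\mathcal A$, and put $U\coloneqq\bigcup_{v\in\mathcal U}Q_v$. Both endpoints of $e$ are in $U$, and the edges of $\gamma$ inside $U$ are $\sigma'$-open. Consider an excursion of $\gamma$ out of $U$, from $x\in Q_v$ to $x'\in Q_{v'}$, with $v,v'\in\mathcal U$. The blocks it visits in between belong to a single component $\mathcal K$ of the complement of $\mathcal U$. We have $v,v'\in\partial\mathcal K\subset\partial\mathcal A$.

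The set $\partial\mathcal K$ is connected. We recall the argument of \cite{Tim}. Suppose that it splits into two non-empty, non-adjacent parts. Every triangle of the adjacency graph contains an even number of edges joining $\mathcal K$ to the first part. The same then holds for every cycle, because triangles generate the cycle space. But $\mathcal K$ and its complement are both connected, so some cycle enters $\mathcal K$ once from the first part and leaves it once to the second. This is a contradiction.

Since $x_0\notin\widehat Q_v$, the path $\gamma$ joins $x$ to the outside of $\widehat Q_v$. Hence $x$ belongs to the main cluster of $v$. Likewise, $x'$ belongs to that of $v'$. The main clusters of the blocks of $\partial\mathcal K$ form a connected set of edges, which are $\sigma'$-open and distinct from $e$. We reroute each excursion through this set.
\end{proof}

\subsection{Properties of $m$ and $\chi$}

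Write $m^\pm(g)\coloneqq\mu_g^\pm(S_0)$, so that $m=m^+$. Put
\[
G_g(y)\coloneqq\Cov_{\mu_g^+}(S_0,S_y)\ge0,\qquad\chi_r(g)\coloneqq\sum_{y\in\Lambda_r}G_g(y).
\]
By comparison, the measures $\mu_g^\pm$ are translation invariant, the functions $m^\pm$ are non-decreasing, and $\theta_n(g)$ decreases to $m^+(g)-m^-(g)$. Each $\theta_n$ is continuous and takes values in $[0,k]$.

\begin{lem}\label{l:basic}
Let $h\in\mathcal D$. Then $m^-(h)=m(h)$ and
\[
m^\pm(g)=m(h)+m'(h)(g-h)+o(|g-h|).
\]
Moreover, $\mu_g^\pm$ and $\mu^\pm_{n,g}$ converge weakly to $\mu_h^+$ as $g\to h$ and $n\to\infty$ jointly.
\end{lem}

\begin{proof}
Up to an additive constant, changing the boundary condition changes $H_{\Lambda_n}$ by $O(n^{d-1})$, uniformly in the configuration. Differentiating the logarithms of the two partition functions in the field, we obtain, for $g<g'$,
\[
|\Lambda_n|\int_g^{g'}(m^+-m^-)(s)\,ds\le\int_g^{g'}\sum_{x\in\Lambda_n}\big(\mu^+_{n,s}(S_x)-\mu^-_{n,s}(S_x)\big)\,ds=O(n^{d-1}).
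\]
So $m^+=m^-$ almost everywhere, and by monotonicity $m(g-)\le m^-(g)\le m(g)$ for every $g$. The first two claims follow. The measures $\mu_h^-$ and $\mu_h^+$ are stochastically ordered and have the same magnetization, so they are equal. For the last claim, bound the expectation of an increasing local function above and below by its expectations under $\mu^\pm_{\ell,g}$, with $\ell$ fixed. Then let $g\to h$, and afterwards $\ell\to\infty$.
\end{proof}

For a measure $\nu$, let $\nu^{[r,\delta]}$ be the probability measure proportional to $\exp(-\delta\sum_{y\in\Lambda_r}S_y)\,\nu$. It is obtained by lowering the field by $\delta$ in $\Lambda_r$.

\begin{lem}\label{l:local}
Fix $r$ and $h$. If $\nu_j\to\mu_h^+$ weakly and $\delta_j\to0$, then
\[
\nu_j(S_0)-\nu_j^{[r,\delta_j]}(S_0)=\delta_j\big(\chi_r(h)+o(1)\big).
\]
In particular, $\chi(h)\le m'(h)<\infty$ for every $h\in\mathcal D$.
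\end{lem}

\begin{proof}
The derivative of $\nu^{[r,\delta]}(S_0)$ in $\delta$ is $-\sum_{y\in\Lambda_r}\Cov_{\nu^{[r,\delta]}}(S_0,S_y)$, so the first claim follows from the mean value theorem. For the second, take $\nu_j=\mu^+_{h+\delta_j}$ with $\delta_j\downarrow0$. By comparison, $\nu_j^{[r,\delta_j]}(S_0)\ge m(h)$. Hence $m'(h)\ge\chi_r(h)$ for all $r$.
\end{proof}

\section{OSSS}\label{s:OSSS}

\subsection{OSSS inequality for monotone measures}

We need the inequality of \cite{DRT,Hut} for explorations whose next step may depend on all the uniform variables used so far. We include the proof for that reason.

\begin{thm}\label{t:OSSS}
Let $\nu$ be a monotone measure on $\{0,1\}^E$. Let $U=(U_1,\dots,U_J)$ be independent uniform variables, with natural filtration $(\mathcal F_j)$. Let $\mathbf b$ be an enumeration of $E$ such that $b_j$ is $\mathcal F_{j-1}$-measurable, and let $\sigma=\Psi_\nu(\mathbf b,U)$. For every stopping time $\tau\le J$ and every increasing function $f$,
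\[
\E\big|\E[f(\sigma)\mid\mathcal F_\tau]-\nu(f)\big|\le2\sum_{b\in E}\P(b\in\{b_1,\dots,b_\tau\})\Cov_\nu(f,\sigma_b).
\]
\end{thm}

\begin{proof}
Let $V$ be an independent copy of $U$. For $0\le j\le J$, set $W^j_i\coloneqq U_i$ if $j<i\le\tau$ and $W_i^j\coloneqq V_i$ otherwise. Put $Y^j\coloneqq\Psi_\nu(\mathbf b,W^j)$, where $\mathbf b$ and $\tau$ are always computed from $U$. Apply Lemma \ref{l:seq}(b) with $\mathcal G_i$ generated by $\mathcal F_{i\vee j}$ and $V_1,\dots,V_i$. It shows that $Y^j$ has law $\nu$ given $\mathcal F_j$, and that $\E[f(Y^0)\mid\mathcal F_\tau]=\E[f(\sigma)\mid\mathcal F_\tau]$. The left-hand side in the statement is therefore at most
\begin{equation}\label{e:telescope}
\E|f(Y^0)-f(Y^J)|\le\sum_{j=1}^J\E\big[\un_{\{j\le\tau\}}|f(Y^{j-1})-f(Y^j)|\big].
\end{equation}

Fix $j$ and condition on $\mathcal F_{j-1}$. This determines $b\coloneqq b_j$ and the event $\{j\le\tau\}$. Denote the conditional expectation by $\E'$. The inputs of $Y^{j-1}$ and $Y^j$ differ only in coordinate $j$. The two configurations are thus ordered, and they are equal if they agree at $b$. Hence
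\[
|f(Y^{j-1})-f(Y^j)|=\big(f(Y^{j-1})-f(Y^j)\big)\big(Y_b^{j-1}-Y_b^j\big).
\]
The two diagonal terms of this product have $\E'$-expectation $\nu(f\sigma_b)$. For the cross terms, note that given $U$ both configurations are non-increasing functions of $V$. Note also that $\E[Y_b^j\mid U]$ and $\E[Y_b^{j-1}\mid U]$ are $\mathcal F_j$-measurable, the first one being equal to $\nu(\sigma_b)$. The Harris inequality gives
\begin{align*}
\E'[f(Y^{j-1})Y_b^j]&\ge\E'\big[\E[f(Y^{j-1})\mid U]\,\nu(\sigma_b)\big]=\nu(f)\nu(\sigma_b),\\
\E'[f(Y^j)Y_b^{j-1}]&\ge\E'\big[\E[f(Y^j)\mid\mathcal F_j]\,\E[Y_b^{j-1}\mid U]\big]=\nu(f)\nu(\sigma_b).
\end{align*}
So $\E'|f(Y^{j-1})-f(Y^j)|\le2\Cov_\nu(f,\sigma_b)$. Inserting this in \eqref{e:telescope} completes the proof.
\end{proof}

\subsection{Exploration process}

Fix $h\in I$, and take $K$ and $\delta_0$ from Section \ref{s:screen}. Let $\Lambda_r\subset\Lambda\subset\Lambda'$ be finite sets. Consider two measures
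\[
\mu=\mu^\zeta_{\Lambda',\hh},\qquad\mu'=\mu^{\zeta'}_{\Lambda',\hh'},\qquad\text{with }\zeta\le\zeta',\quad\hh\le\hh',\quad\hh=\hh'\text{ on }\Lambda_r.
\]
Put $\Delta_z\coloneqq h'_z-h_z$. We measure the discrepancy at $z\in\Z^d$ by
\[
a_z\coloneqq\begin{cases}\Delta_z+\mu'(S_z)-\mu(S_z)&\text{if $z\in\Lambda$ and $|h_z-h|\le\delta_0$,}\\1&\text{otherwise.}\end{cases}
\]

\begin{prop}\label{p:key}
There is a constant $C_0$, depending only on $d$, $k$ and $K$, such that the numbers
\[
\pi_y\coloneqq C_0\sum_{z\in\Z^d}e^{-|z-y|/K}a_z
\]
satisfy
\begin{equation}\label{e:key}
\Big(1-\sum_{y\in\Lambda_r}\pi_y\Big)\big(\mu'(S_0)-\mu(S_0)\big)\le\sum_{y\in\Lambda\setminus\Lambda_r}\pi_y\big(\Cov_{\mu'}(S_0,S_y)+\Cov_\mu(S_0,S_y)\big).
\end{equation}
If the common field on $\Lambda_r$ is a constant $g$, then also
\begin{equation}\label{e:key2}
\mu'(S_0)-\mu(S_0)\le\theta_r(g)\sum_{y\in\Lambda_r}\pi_y.
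\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1: marks.} Given $\sigma$ with law $\mu'$, mark each bit of a site $y\in\Lambda\setminus\Lambda_r$ that equals $1$, independently and with probability $1-e^{-\Delta_y}$. Let $\mathcal M$ be the set of marked bits, and write $\Delta_b=\Delta_y$ when $b$ is a bit of $y$. The joint law is
\[
\widehat\mu(\sigma,\mathcal M)=\mu'(\sigma)\,e^{-\sum_{y\in\Lambda}\Delta_yS_y}\,\un_{\{\sigma\equiv1\text{ on }\mathcal M\}}\prod_{b\in\mathcal M}(e^{\Delta_b}-1).
\]
Regard the marks as additional bits. Then $\widehat\mu$ is monotone: the constraint is stable under $\vee$ and $\wedge$, and the other factors multiplying $\mu'$ are products of functions of one bit. Given $\mathcal M$, the configuration has field $\hh$ in $\Lambda$ and is conditioned to equal $1$ on $\mathcal M$. In particular $\mu\preccurlyeq\widehat\mu(\,\cdot\mid\mathcal M)$. Finally,
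\begin{equation}\label{e:mark}
\Cov_{\widehat\mu}(S_0,\un_{\{b\in\mathcal M\}})=(1-e^{-\Delta_y})\Cov_{\mu'}(S_0,\sigma_b)\le a_y\Cov_{\mu'}(S_0,\sigma_b).
\end{equation}

\emph{Step 2: the exploration.} We construct $(\xi,\mathcal M)$ with law $\widehat\mu$ and $\eta$ with law $\mu$ sequentially. All the marks are sampled first. After that, bits are \emph{revealed} one at a time, in $\xi$ and $\eta$ simultaneously and with the same uniform variable. At any stage, a block $v$ is \emph{active} if one of the following holds:
\begin{itemize}
\item $\widehat Q_v\not\subset\Lambda$;
\item $\widehat Q_v$ contains a marked bit, or a revealed bit at which $\xi$ and $\eta$ differ;
\item all bits of $\widehat Q_v$ are revealed, and $v$ is not good for $\eta$.
\end{itemize}
As long as some active block $v$ has an unrevealed bit in $\Lambda\cap(Kv+\Lambda_{4K})$, we reveal the first such bit in a fixed order. When none is left, the exploration ends. We then sample the other bits of $\Lambda'$ in the same way, without counting them as revealed. By Lemma \ref{l:seq}, the configurations have the announced laws and $\eta\le\xi$.

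Let $\mathcal A$ be the final set of active blocks, and let $W$ be the set of unrevealed sites of $\Lambda$. Each $v\in\partial\mathcal A$ is entirely revealed, hence good. The set $W$ contains no marked bit and avoids $\widehat Q_v$ for $v\in\mathcal A\cup\partial\mathcal A$. Lemma \ref{l:screen} thus applies to any two boundary conditions that extend the revealed parts of $\xi$ and $\eta$ and agree on $W$. Consequently,
\begin{equation}\label{e:same}
\text{at the end of the exploration, $\xi$ and $\eta$ have the same conditional law on $W$.}
\end{equation}

\emph{Step 3: the probability of being revealed.} Let $\alpha_v\coloneqq\P(v\in\mathcal A)$. We claim that
\begin{equation}\label{e:alpha}
\alpha_v\le k\sum_{z\in\widehat Q_v}a_z+\epsilon\sum_{|v'-v|\le7}\alpha_{v'}.
\end{equation}
This is trivial unless $\widehat Q_v\subset\Lambda$ and $|h_z-h|\le\delta_0$ on $\widehat Q_v$, so assume both. A site $z\in\widehat Q_v$ carries a mark with probability at most $k\Delta_z$. Since $\eta\le\xi$, it carries a disagreement with probability at most $\mu'(S_z)-\mu(S_z)$. This accounts for the first sum. Now consider the step, if there is one, at which a bit of $\widehat Q_v$ is about to be revealed for the first time. By Lemma \ref{l:seq}(b) and \eqref{e:good}, the conditional probability at that step that $v$ is not good for $\eta$ is at most $\epsilon$. Such a step can occur only if some $v'$ with $|v'-v|\le7$ is in $\mathcal A$. This proves \eqref{e:alpha}.

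Since $\epsilon15^d=e^{-7}$ and $\alpha_v\le1$, iterating \eqref{e:alpha} gives
\[
\alpha_v\le\sum_{v'}\ \sum_{j\ge|v-v'|/7}e^{-7j}\,k\sum_{z\in\widehat Q_{v'}}a_z\le2k\sum_{v'}e^{-|v-v'|}\sum_{z\in\widehat Q_{v'}}a_z.
\]
Let $p_y$ be the probability that the exploration reveals the bits of $y$. It is at most the sum of $\alpha_v$ over the blocks with $|y-Kv|\le4K$. We can therefore choose $C_0$ so that $2(p_y+a_y)\le\pi_y$ for all $y\in\Lambda$.

\emph{Step 4: conclusion.} Let $\tau$ be the first time at which the exploration has either ended or selected a bit of $\Lambda_r$ as the next one. Let $\mathcal E$ be the event that it has ended, so that $\P(\mathcal E^c)\le\sum_{y\in\Lambda_r}\pi_y$. Put
\[
Z'\coloneqq\E[S_0(\xi)\mid\mathcal F_\tau],\qquad Z\coloneqq\E[S_0(\eta)\mid\mathcal F_\tau].
\]
By \eqref{e:same}, $Z'=Z$ on $\mathcal E$. Hence
\[
\P(\mathcal E)\big(\mu'(S_0)-\mu(S_0)\big)\le\E|Z'-\mu'(S_0)|+\E|Z-\mu(S_0)|.
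\]
Before time $\tau$, only marks and bits of $\Lambda\setminus\Lambda_r$ are sampled. By Theorem \ref{t:OSSS} for $\widehat\mu$ and by \eqref{e:mark}, the first term is at most $\sum_{y\in\Lambda\setminus\Lambda_r}2(p_y+a_y)\Cov_{\mu'}(S_0,S_y)$. For the second term, apply Theorem \ref{t:OSSS} to $\mu$, conditionally on the variables used for the marks. This gives the bound $\sum_{y\in\Lambda\setminus\Lambda_r}2p_y\Cov_\mu(S_0,S_y)$, and \eqref{e:key} follows.

Suppose finally that the field equals $g$ on $\Lambda_r$. No bit of $\Lambda_r$ is revealed by time $\tau$, so $Z$ and $Z'$ both lie between $\mu^-_{r,g}(S_0)$ and $\mu^+_{r,g}(S_0)$. Thus $Z'-Z\le\theta_r(g)\un_{\mathcal E^c}$, which gives \eqref{e:key2}.
\end{proof}

\subsection{Finite-size criterion and linear response}

\begin{lem}\label{l:finite}
Let $h\in I$. There is $\epsilon_0>0$, depending only on $d$, $k$ and $K$, with the following property. If $|g-h|\le\delta_0$ and $|\Lambda_r|\,\theta_r(g)\le\epsilon_0$ for some $r\ge1$, then
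\[
\theta_n(g)\le ke^{1-\gamma n}\quad\text{for all $n$},\qquad\text{where }\gamma\coloneqq\min\Big(\frac1r,\frac1{2K}\Big).
\]
\end{lem}

\begin{proof}
Set $\theta_n\coloneqq k$ for $n<0$. The bound is obvious for $n\le r$. For $n>r$, apply \eqref{e:key2} to $\mu^-_{n,g}$ and $\mu^+_{n,g}$, with $\Lambda=\Lambda'=\Lambda_n$. By comparison, $a_z\le\theta_{n-|z|}(g)$ for all $z$. Using the bound inductively for smaller indices, we get
\[
\theta_n(g)\le C_0\epsilon_0\sum_{x\in\Z^d}e^{-|x|/K}\theta_{n-r-|x|}(g)\le ke^{1-\gamma n}\cdot eC_0\epsilon_0\sum_{x\in\Z^d}e^{-|x|/(2K)}.
\]
Choose $\epsilon_0$ so that the last factor equals $1$.
\end{proof}

\begin{prop}\label{p:response}
We have $m'(h)=\chi(h)$ for all but countably many $h\in\mathcal D$.
\end{prop}

\begin{proof}
The set $\{(h,\chi(h)):h\in\mathcal D\}\subset\R^2$ has at most countably many isolated points. We may therefore assume that there are $h_j\in\mathcal D\setminus\{h\}$ with $h_j\to h$ and $\chi(h_j)\to\chi(h)$. By Lemma \ref{l:basic}, $G_{h_j}\to G_h$ pointwise. Fix $r$, and put $\delta_j\coloneqq h_j-h$ and $\nu_j\coloneqq(\mu^+_{h_j})^{[r,\delta_j]}$. Lemma \ref{l:local} gives
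\begin{equation}\label{e:nonlocal}
\frac{\nu_j(S_0)-m(h)}{\delta_j}\longrightarrow m'(h)-\chi_r(h).
\end{equation}

We first bound the covariances of $\nu_j$. Its density $\varphi_j$ with respect to $\mu^+_{h_j}$ depends only on $\Lambda_r$ and tends to $1$ uniformly. With $F_j\coloneqq(S_0-\nu_j(S_0))(\varphi_j-1)$, we have
\[
\Cov_{\nu_j}(S_0,S_y)=G_{h_j}(y)+\Cov_{\mu^+_{h_j}}(F_j,S_y)\le G_{h_j}(y)+2\|F_j\|_\infty\sum_{x\in\Lambda_r}G_{h_j}(y-x).
\]
The inequality holds because $2\|F_j\|_\infty\sum_{x\in\Lambda_r}S_x-F_j$ is increasing. These covariances are thus summable, and
\begin{equation}\label{e:tail}
\limsup_{j\to\infty}\sum_{y\notin\Lambda_r}\Cov_{\nu_j}(S_0,S_y)\le\chi(h)-\chi_r(h).
\end{equation}

Take $j$ large, so that $|\delta_j|\le\delta_0$. Apply \eqref{e:key} with $\Lambda=\Lambda_n$, $\Lambda'=\Lambda_{n'}$ and $\zeta=\zeta'=\mathbf 1$. One of the two fields is the constant $h$. The other equals $h$ on $\Lambda_r$ and $h_j$ elsewhere, and the sign of $\delta_j$ decides which is the larger. As $n'\to\infty$, the two measures converge to $\mu_h^+$ and $\nu_j$. For $z\in\Lambda_n$, the limit of $a_z$ is at most $|\delta_j|+|m(h_j)-m(h)|$, by comparison. So the limit of $\pi_y$ is at most
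\[
C|\delta_j|+C_0\sum_{z\notin\Lambda_n}e^{-|z-y|/K},
\]
with $C$ independent of $r$, $j$ and $n$. The last sum is bounded, and tends to $0$ for each $y$ as $n\to\infty$. Dominated convergence yields
\[
\big(1-C|\Lambda_r||\delta_j|\big)\,|\nu_j(S_0)-m(h)|\le C|\delta_j|\sum_{y\notin\Lambda_r}\big(\Cov_{\nu_j}(S_0,S_y)+G_h(y)\big).
\]
By \eqref{e:nonlocal} and \eqref{e:tail}, we conclude that $|m'(h)-\chi_r(h)|\le2C(\chi(h)-\chi_r(h))$. Now let $r\to\infty$.
\end{proof}

\subsection{Proofs of Theorems \ref{t:IPS} and \ref{t:main}}

The remaining ingredient is the following.

\begin{prop}\label{p:decay}
If $h\in\mathcal D$ and $m'(h)=\chi(h)$, then $\sup_{n\ge1}n^{d+1}\theta_n(h)<\infty$.
\end{prop}

We first deduce the results of the introduction from it, and prove it afterwards.

\begin{proof}[Proof of Theorem \ref{t:main}]
If $h\in\mathcal D$ and $m'(h)=\chi(h)$, then Proposition \ref{p:decay} and Lemma \ref{l:finite} give exponential mixing at $h$.

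Conversely, assume exponential mixing at $h$. Then $|\Lambda_r|\theta_r(h)<\epsilon_0$ for some $r\geq1$. By continuity of $\theta_r$ and Lemma \ref{l:finite}, $\theta_n(g)$ decays exponentially, uniformly for $g$ in an open interval around $h$. In particular the set in (c) is open. On this interval, $\mu_g^+$ is weakly continuous in $g$, as it equals $\mu_g^-$. Conditioning on the configuration outside $\Lambda_{|y|-1}$ shows that
\[
0\le\Cov_{\mu^+_{n,g}}(S_0,S_y)\le k\,\theta_{|y|-1}(g)\quad\text{for }1\le|y|\le n.
\]
So $\chi$ is finite and continuous on the interval. We may also let $n\to\infty$ in the identity
\[
\mu^+_{n,g}(S_0)-\mu^+_{n,h}(S_0)=\int_h^g\sum_{y\in\Lambda_n}\Cov_{\mu^+_{n,s}}(S_0,S_y)\,ds.
\]
This gives $m(g)-m(h)=\int_h^g\chi(s)\,ds$, and proves (a).

Part (b) follows from (a) and Proposition \ref{p:response}. Part (c) follows from (b), since the monotone function $m$ has a finite derivative almost everywhere.
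\end{proof}

\begin{proof}[Proof of Theorem \ref{t:IPS} and Corollary \ref{c:dense}]
The generator $L_h$ is reversible for the model of type (A) with interaction $\Phi$ and field $h$. Martinelli and Olivieri \cite[Theorem 3.1]{MO} proved that a translation-invariant, finite-range, monotone and reversible IPS with positive rates is exponentially ergodic if and only if $\theta_n$ decays exponentially. Theorem \ref{t:IPS} thus follows from Theorem \ref{t:main}(c), and it implies density. By Lemma \ref{l:finite}, $L_0$ is exponentially ergodic exactly when $|\Lambda_r|\theta_r(0)<\epsilon_0$ for some $r\ge1$. Here $\epsilon_0$ depends only on $d$ and $R$, and $\theta_r(0)$ is a continuous function of the rates. The condition is therefore open.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:potts}]
Take $p>\pslab$ at which the random-cluster model is exponentially mixing. Let $|x|$ be large and $n\coloneqq\lfloor|x|/4\rfloor$. If the cluster of the origin has finite radius $j\ge n$, then $\Lambda_{2j}$ is not regular. By \eqref{e:pisztora}, outside an event of probability $Ce^{-cn}$, each of $0$ and $x$ lies in an infinite cluster if and only if it is connected to distance $n$. Outside that event the two colours are conditionally independent given the edges. Their conditional laws are determined by the bits of $\Lambda_n$ and of $x+\Lambda_n$ respectively. Up to an exponentially small error, the covariance to be bounded is thus $\Cov_{\mu_h^+}(F,F')$, where $F$ and $F'$ take values in $[0,1]$ and depend on these two boxes. By the coupling of Lemma \ref{l:seq}, the conditional expectation of $F$ given the bits outside $\Lambda_{2n}$ varies by at most $|\Lambda_n|\theta_n(h)$. This bounds $|\Cov_{\mu_h^+}(F,F')|$.
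\end{proof}

\begin{proof}[Proof of Proposition \ref{p:decay}]
Write $D\coloneqq d+1$, $\chi\coloneqq\chi(h)$ and $\chi_r\coloneqq\chi_r(h)$. The constants $C_1,C_2,C_3$ below depend on the model and on $h$ only. In particular they do not depend on the parameters $T$ and $r$ introduced in Step 3.

\emph{Step 1: an envelope for the boundary influence.} Since $\theta_n$ need not be monotone in the field, we have to control it at all fields at once. Let $\ell(g)\coloneqq m(h)+\chi\cdot(g-h)$, and define
\[
e(s)\coloneqq\sup_{0<|g-h|\le s}\ \max_\pm\frac{|m^\pm(g)-\ell(g)|}{|g-h|},\qquad\psi(g)\coloneqq\int_0^{2|g-h|}\big(e(s)+\min(s,1)\big)\,ds.
\]
By Lemma \ref{l:basic} and the assumption $m'(h)=\chi$, the non-decreasing function $e$ is bounded and tends to $0$ at $0$. Therefore $\psi(h)=0$, $\psi(g)\to\infty$ as $|g|\to\infty$, and
\begin{equation}\label{e:psi}
|m^\pm(g)-\ell(g)|\le\psi(g),\quad\text{with strict inequality for }g\ne h.
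\end{equation}
Moreover, the Lipschitz constant $\lambda(s)$ of $\psi$ on $[h-s,h+s]$ is bounded in $s$ and tends to $0$ with $s$. Set
\[
\bar\theta_n\coloneqq\max_{g\in\R}\big(\theta_n(g)-2\psi(g)\big)\ge\theta_n(h)\ge0,
\]
and let $g_n$ be a maximizer. Since $2\psi(g_n)\le\theta_n(g_n)\le k$, the sequence $(g_n)$ is bounded. Any limit point $g$ satisfies $2\psi(g)\le\theta_j(g)$ for every $j$, because the $\theta_j$ are continuous and decrease with $j$. Hence $2\psi(g)\le m^+(g)-m^-(g)$, and \eqref{e:psi} forces $g=h$. So $g_n\to h$, and $\theta_n(g_n)\to0$ by Lemma \ref{l:basic}.

\emph{Step 2: choice of a scale.} Suppose, for a contradiction, that $n^D\bar\theta_n$ is unbounded. Then there are arbitrarily large $N$ such that
\[
N^D\bar\theta_N=\max_{1\le n\le N}n^D\bar\theta_n\ge1.
\]
All limits below are taken along such $N$. Put $g\coloneqq g_N$ and $u\coloneqq\theta_N(g)=\bar\theta_N+2\psi(g)$. Then $g\to h$, $u\to0$ and $uN^D\ge1$. For $\delta\ge0$, the definition of $\bar\theta_n$ and \eqref{e:psi} give
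\[
\mu^+_{n,g+\delta}(S_0)\le\theta_n(g+\delta)+m^-(g+\delta)\le\bar\theta_n+\ell(g+\delta)+3\psi(g+\delta).
\]
In the same way, $\mu^-_{n,g-\delta}(S_0)\ge-\bar\theta_n+\ell(g-\delta)-3\psi(g-\delta)$. For $1\le n\le N$ we have $2\bar\theta_n+6\psi(g)\le3u(N/n)^D$. Subtracting the two bounds, we find
\begin{equation}\label{e:Gamma}
\Gamma_n(\delta)\coloneqq\mu^+_{n,g+\delta}(S_0)-\mu^-_{n,g-\delta}(S_0)\le3u(N/n)^D+\delta\big(2\chi+6\lambda(|g-h|+\delta)\big).
\end{equation}

\emph{Step 3: a differential inequality.} For $z\in\Z^d$, define
\[
\rho(z)\coloneqq\max(N+1-|z|,1),\qquad w(z)\coloneqq u\,\big(N/\rho(z)\big)^D.
\]
Fix $T>1$ and $r\ge1$. For $t\in[0,T]$, let $\mu'_t$ be the measure on $\Lambda_N$ with boundary condition $\mathbf 1$, field $g$ on $\Lambda_r$, and field $g+tw$ elsewhere. Let $\mu_t$ be the measure with boundary condition $\mathbf 0$, field $g$ on $\Lambda_r$, and field $g-tw$ elsewhere. The function $\Theta(t)\coloneqq\mu'_t(S_0)-\mu_t(S_0)$ satisfies $\Theta(0)=u$ and
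\begin{equation}\label{e:russo}
\Theta'(t)=\sum_{y\in\Lambda_N\setminus\Lambda_r}w(y)\big(\Cov_{\mu'_t}(S_0,S_y)+\Cov_{\mu_t}(S_0,S_y)\big)\ge0.
\end{equation}

We apply Proposition \ref{p:key} to $\mu_t$ and $\mu'_t$, with $\Lambda=\Lambda'=\Lambda_N$ and $t\in[1,T]$. Take $N$ so large that $|g-h|\le\delta_0/2$. We claim that
\begin{equation}\label{e:a}
a_z\le C_1tw(z)\quad\text{for all }z\in\Z^d.
\end{equation}
If $\rho(z)=1$, then $w(z)\ge1$ and $a_z\le k+2tw(z)$. If the field of $\mu_t$ at $z$ differs from $h$ by more than $\delta_0$, then $tw(z)\ge\delta_0/2$ and $a_z=1$. In the remaining case, let $n\coloneqq\lfloor\rho(z)/2\rfloor$, so that $\rho(z)/3\le n\le N$. The box $z+\Lambda_n$ lies in $\Lambda_N$, and $w\le2^Dw(z)$ on it. By comparison,
\[
a_z\le2tw(z)+\Gamma_n\big(2^Dtw(z)\big).
\]
Since $u(N/n)^D\le3^Dw(z)$ and $\lambda$ is bounded, \eqref{e:Gamma} gives \eqref{e:a} in this case too.

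We have $\rho(y)\le\rho(z)(1+|z-y|)$, hence $w(z)\le w(y)(1+|z-y|)^D$. So \eqref{e:a} implies $\pi_y\le C_2tw(y)$ for every $y$. As $T$ and $r$ are fixed and $u\to0$, it follows that $\sum_{y\in\Lambda_r}\pi_y\le1/2$ for large $N$. Now \eqref{e:key} and \eqref{e:russo} give
\[
\Theta(t)\le C_3\,t\,\Theta'(t)\quad\text{for }1\le t\le T,\qquad C_3\coloneqq2C_2.
\]
Since $\Theta(1)\ge u>0$, integration yields
\begin{equation}\label{e:lower}
\Theta(T)\ge T^{1/C_3}u.
\end{equation}

\emph{Step 4: an upper bound.} Let $n\coloneqq\lfloor N/2\rfloor$ and $\delta\coloneqq2^DTu$. Then $Tw\le\delta$ on $\Lambda_n$, and $\delta\to0$. By comparison,
\[
\Theta(T)\le(\mu^+_{n,g+\delta})^{[r,\delta]}(S_0)-(\mu^-_{n,g-\delta})^{[r,-\delta]}(S_0).
\]
Both $\mu^+_{n,g+\delta}$ and $\mu^-_{n,g-\delta}$ converge to $\mu_h^+$, by Lemma \ref{l:basic}. By Lemma \ref{l:local}, the right-hand side equals $\Gamma_n(\delta)-2\delta(\chi_r+o(1))$. Using \eqref{e:Gamma} once more, we obtain
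\begin{equation}\label{e:upper}
\Theta(T)\le u\big(3^{D+1}+2^{D+1}T(\chi-\chi_r)+o(1)\big).
\end{equation}

Combine \eqref{e:lower} and \eqref{e:upper}, divide by $u$, and let $N\to\infty$. This gives
\[
T^{1/C_3}\le3^{D+1}+2^{D+1}T(\chi-\chi_r)\quad\text{for all $T>1$ and $r\ge1$}.
\]
Letting first $r\to\infty$ and then $T\to\infty$ produces a contradiction. So $n^D\bar\theta_n$ is bounded, and so is $n^D\theta_n(h)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AD} R.~Ahlswede and D.~E.~Daykin. An inequality for the weights of two families of sets, their unions and intersections. \emph{Z. Wahrsch. Verw. Gebiete} 43 (1978), 183--185.

\bibitem{AB} M.~Aizenman and D.~J.~Barsky. Sharpness of the phase transition in percolation models. \emph{Comm. Math. Phys.} 108 (1987), 489--526.

\bibitem{ABF} M.~Aizenman, D.~J.~Barsky and R.~Fern\'andez. The phase transition in a general class of Ising-type models is sharp. \emph{J. Stat. Phys.} 47 (1987), 343--374.

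\bibitem{AP} M.~Aizenman and R.~Peled. A power-law upper bound on the correlations in the 2D random field Ising model. \emph{Comm. Math. Phys.} 372 (2019), 865--892.

\bibitem{BDM} J.~B\'erard, B.~Dembin and L.~Mar\^ech\'e. Sharpness for monotone absorbing Interacting Particle Systems. arXiv preprint, October 2025.

\bibitem{BM} J.~van den Berg and C.~Maes. Disagreement percolation in the study of Markov fields. \emph{Ann. Probab.} 22 (1994), 749--763.

\bibitem{BG} C.~Bezuidenhout and G.~Grimmett. Exponential decay for subcritical contact and percolation processes. \emph{Ann. Probab.} 19 (1991), 984--1009.

\bibitem{CS} C.~Campailla and J.~M.~Swart. Equivalence of finite and infinite survival and sharpness of the phase transition for additive particle systems. arXiv:2611.11441, 2026.

\bibitem{DGR} H.~Duminil-Copin, S.~Goswami and A.~Raoufi. Exponential decay of truncated correlations for the Ising model in any dimension for all but the critical temperature. \emph{Comm. Math. Phys.} 374 (2020), 891--921.

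\bibitem{DRT} H.~Duminil-Copin, A.~Raoufi and V.~Tassion. Sharp phase transition for random-cluster and Potts models via decision trees. \emph{Ann. of Math.} 189 (2019), 75--99.

\bibitem{Gri} G.~Grimmett. \emph{The Random-Cluster Model}. Springer, 2006.

\bibitem{GKPPS} T.~S.~Gunaratnam, D.~Krachun, C.~Panagiotis, R.~Panis and F.~Severo. Supercritical sharpness for the random cluster representation of real-valued spin models. arXiv:2608.18045, 2026.

\bibitem{Hut} T.~Hutchcroft. New critical exponent inequalities for percolation and the random cluster model. \emph{Probab. Math. Phys.} 1 (2020), 147--165.

\bibitem{MO} F.~Martinelli and E.~Olivieri. Approach to equilibrium of Glauber dynamics in the one phase region. I. The attractive case. \emph{Comm. Math. Phys.} 161 (1994), 447--486.

\bibitem{Men} M.~V.~Menshikov. Coincidence of critical points in percolation problems. \emph{Dokl. Akad. Nauk SSSR} 288 (1986), 1308--1311.

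\bibitem{OSSS} R.~O'Donnell, M.~Saks, O.~Schramm and R.~A.~Servedio. Every decision tree has an influential variable. In \emph{46th Annual IEEE Symposium on Foundations of Computer Science} (2005), 31--39.

\bibitem{Ott} S.~Ott. Weak mixing and analyticity of the pressure in the Ising model. \emph{Comm. Math. Phys.} 377 (2020), 675--696.

\bibitem{Pis} A.~Pisztora. Surface order large deviations for Ising, Potts and percolation models. \emph{Probab. Theory Related Fields} 104 (1996), 427--466.

\bibitem{Tim} \'A.~Tim\'ar. Boundary-connectivity via graph theory. \emph{Proc. Amer. Math. Soc.} 141 (2013), 475--480.

\end{thebibliography}

\end{document}
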